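\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\title[Fermi curves of finite genus and separability]{Two Fermi curves of finite genus force a periodic potential to be separable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\db}{\bar\partial}
\newcommand{\zb}{\bar z}
\DeclareMathOperator{\im}{Im}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a lattice in $\R^2$ and let $V$ be a real, bounded, $\Gamma$-periodic potential. We prove that if the complex Fermi curves of $-\Delta+V$ have finite genus at two different real energies, then $V=V_1(x_1)+V_2(x_2)$ in suitable Cartesian coordinates, with $V_1$ and $V_2$ one dimensional finite-gap potentials. One energy is not enough. This is a sharp form of the theorem of Feldman, Kn\"orrer and Trubowitz that Lam\'e's equation has no two dimensional analogue, which assumes that the whole Bloch variety is algebraic. We deduce that two Fermi curves determine a separable finite-gap potential, up to Floquet isospectrality of its components, among all real potentials. We also show that Lam\'e's equation has no analogue in any dimension $d\geq 3$.
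\end{abstract}

\maketitle

\section{Introduction and main results}

Let $\Gamma$ be a lattice in $\R^d$, $d\geq2$, with dual lattice
$\Gamma^*=\{n\in\R^d: n\cdot\gamma\in2\pi\Z \text{ for all }\gamma\in\Gamma\}$.
Throughout the paper, a potential is a real-valued function $V\in L^\infty(\R^d/\Gamma)$. We write $[f]$ for the average of a periodic function $f$. For $k\in\C^d$, let
\[
H_V(k)=(-i\nabla+k)^2+V \quad\text{on } L^2(\R^d/\Gamma).
\]
If $H_V(k)\mu=\lambda\mu$, then $\psi=e^{ik\cdot x}\mu$ solves $-\Delta\psi+V\psi=\lambda\psi$. It is called a Bloch solution with quasi-momentum $k$.

\begin{definition}
The Bloch variety $B(V)$ is the set of $(k,\lambda)\in\C^{d+1}$ such that $\lambda$ is an eigenvalue of $H_V(k)$. The Fermi variety at the energy $\lambda$ is $F_\lambda(V)=\{k:(k,\lambda)\in B(V)\}$. Potentials $X$ and $Y$ are Floquet isospectral if $B(X)=B(Y)$, and Fermi isospectral at $\lambda$ if $F_\lambda(X)=F_\lambda(Y)$.
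\end{definition}

See \cite{ku} for background. We ask how far the geometry of a few Fermi varieties restricts the potential, and in particular when it forces the variables to separate.

In dimension three and higher, one Fermi variety carries much information. It detects separability on $\R^3$ \cite{bkt}, and on $\Z^d$ with $d\geq3$ and coprime periods \cite{liu1}. In the plane it carries far less. Liu \cite{liu2} proved that Fermi isospectral potentials on $\Z^2$ have Floquet isospectral components, up to constants, provided that both are already known to be separable. He used this to verify, for separable potentials, the conjecture of Gieseker, Kn\"orrer and Trubowitz \cite{gkt} that only constant real potentials have a reducible Fermi curve. Without separability the conjecture is false \cite{bfl}. So one Fermi curve can be very degenerate although the potential has no evident structure. We show that on $\R^2$ this cannot happen at two energies, even under the weakest classical notion of degeneracy.

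\begin{definition}
A periodic potential on $\R$ is finite-gap if its spectrum contains a half-line; constants are included. A potential $V$ on $\R^d$ is separable finite-gap if $V=V_1(x_1)+\cdots+V_d(x_d)$ in some Cartesian coordinates, with every $V_j$ finite-gap. For $d=2$, we say that $V$ is finite-gap at $\lambda$ if the normalization of $F_\lambda(V)/\Gamma^*$ has finite genus.
\end{definition}

Operators that are finite-gap at one energy were introduced by Dubrovin, Krichever and Novikov \cite{dkn}, and Veselov and Novikov \cite{vn} expressed such potentials by Prym theta functions. They are abundant: Krichever \cite{kr89} showed that they are dense among periodic potentials (see also \cite{ikn}). At the other extreme is the following theorem of Feldman, Kn\"orrer and Trubowitz.

\begin{theorem}\label{thmfkt}\cite{fkt}
Let $d=2$ and let $V$ be continuous. If all Bloch eigenvalues and multipliers of $V$ are parametrized by an algebraic surface, in the sense of \cite{fkt}, then $V$ is separable finite-gap.
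\end{theorem}

The hypothesis of Theorem \ref{thmfkt} involves all energies at once. It leaves open whether a non-separable potential can be finite-gap at several energies, or at a sequence of them. Our main result answers this question.

\begin{theorem}\label{thm1}
Let $d=2$. The following statements are equivalent.
\begin{enumerate}
\item $V$ is finite-gap at two different real energies.
\item $V$ is finite-gap at every $\lambda\in\C$.
\item $V$ is separable finite-gap.
\end{enumerate}
\end{theorem}

\begin{remark}
The two energies may lie inside or outside the spectrum, and the Fermi curves may be singular or reducible. By Krichever's density theorem, two cannot be replaced by one. It is essential that $V$ is real and bounded, as the elliptic Calogero--Moser potentials and their imaginary translates show \cite{ceo}.
\end{remark}

Our first application concerns isospectrality. It is a counterpart on $\R^2$ of the theorem of \cite{liu2}, in which $X$ is not assumed to be separable.

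\begin{theorem}\label{thm2}
Let $d=2$ and let $Y=Y_1(x_1)+Y_2(x_2)$ be separable finite-gap. Assume that $X$ and $Y$ are Fermi isospectral at two different real energies. Then $X=X_1(x_1)+X_2(x_2)$ in the same coordinates and, up to a constant, $X_j$ is Floquet isospectral to $Y_j$, $j=1,2$.
\end{theorem}

Our method does not cover separable potentials $Y$ with infinitely many gaps.

The second application extends Theorem \ref{thmfkt} to every dimension. An algebraically simple eigenvalue of $H_V(k_0)$ continues to a holomorphic function $\lambda(k)$ near $k_0$. Let $J(V)$ be the set of all jets $(\lambda,\nabla\lambda,\nabla^2\lambda)(k_0)$ obtained in this way.

\begin{definition}
We say that $V$ has an algebraic dispersion relation if $J(V)$ is contained in an algebraic set of dimension at most $d$.
\end{definition}

This holds whenever $B(V)/\Gamma^*$ is parametrized by a $d$ dimensional algebraic variety on which $\lambda$ and $dk_1,\dots,dk_d$ are rational.

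\begin{theorem}\label{thm3}
Let $d\geq2$. A potential has an algebraic dispersion relation if and only if it is separable finite-gap.
\end{theorem}

The proofs do not use Theorem \ref{thmfkt}. Our strategy is to complexify the space variable. Finite genus at one energy implies that $V$ and its Bloch solutions extend meromorphically to $\C^2$. The absence of logarithms in these solutions imposes a condition along each polar curve of $V$, and the energy enters this condition multiplied by the curvature of the curve. Two energies therefore make all polar curves straight. Since $V$ is real and has no real poles, a descent argument shows that these lines meet only at right angles.

Several ingredients have predecessors. The description of the Fermi curve near infinity is standard \cite{kr89,fktbook}. The continuation argument combines the Cauchy--Baker--Akhiezer kernel of \cite{go} with determinants as in \cite{sw}. The conditions at a pole go back to \cite{dg} in one variable and to \cite{cfv} for hyperplanes; at a single energy a condition of this kind is used in \cite{kr06}. Berest and Veselov \cite{bv} proved that poles lie on hyperplanes under an integrability assumption involving all energies.

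The paper is arranged as follows. Section \ref{S2} describes the Fermi curve near infinity. The meromorphic continuation is constructed in Section \ref{S3}, and its poles are located in Section \ref{S4}. Section \ref{S5} contains the proofs of Theorems \ref{thm1}, \ref{thm2} and \ref{thm3}.

\section{Basics of Fermi curves}\label{S2}

In Sections \ref{S2}--\ref{S4}, $d=2$. In Sections \ref{S2} and \ref{S3} we fix a real energy $\lambda$. Replacing $V$ by $V-\lambda$, we assume there that $\lambda=0$, and we write $F=F_0(V)$.

Let $z=x_1+ix_2$ and $\zb=x_1-ix_2$, so that $\Delta=4\partial\db$. For $x\in\C^2$ these are independent variables. We regard $\Gamma^*$ as a subset of $\C$ and use the coordinates
\[
\zeta=\frac{k_1+ik_2}{2},\qquad \eta=\frac{k_1-ik_2}{2},\qquad k\cdot x=\zeta\zb+\eta z .
\]
The operator $H_0(k)$ multiplies $e^{in\cdot x}$ by
\[
p_n=4(\zeta+n/2)(\eta+\bar n/2).
\]
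The curve $F$ is invariant under $\Gamma^*$, under $k\mapsto-k$ (transposition), and under $k\mapsto-\bar k$ (complex conjugation).

Fix $\delta>0$ with $|n|\geq32\delta$ for all $n\in\Gamma^*\setminus\{0\}$. If $|\eta|\leq4\delta$, $n\neq0$ and $|\zeta+n/2|\geq\delta$, then
\begin{equation}\label{pn}
|p_n|\geq|n|\,|\zeta+n/2|\geq c|\zeta| .
\end{equation}
For large $\zeta$, the Fourier modes satisfying \eqref{pn} can be eliminated from $H_V(k)\mu=0$ by a Neumann series. We do this in two regions.

{\bf The regular sheet.} Let $\zeta$ be large with $\operatorname{dist}(\zeta,\Gamma^*/2)>\delta$, and let $|\eta|\leq 4\delta$. Only the mode $n=0$ remains, and $F$ is given by a holomorphic equation
\begin{equation}\label{sheet}
4\zeta\eta+[V]+O(|\zeta|^{-1})=0 .
\end{equation}
By Rouch\'e's theorem it has exactly one root $\eta=\eta(\zeta)$. This root is simple, holomorphic in $\zeta$ and $O(|\zeta|^{-1})$. It is odd in $\zeta$ by uniqueness. The kernel of $H_V(k)$ is spanned by a function $\mu(x,\zeta)$ with $[\mu]=1$ and $\|\mu-1\|_{L^2}=O(|\zeta|^{-1})$. Let $S\subset F$ be the graph of $\eta(\zeta)$ over the unbounded component of this region.

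{\bf The handles.} Let $l\in\Gamma^*$ be large, and let $|\zeta-l/2|<4\delta$, $|\eta|<4\delta$. The modes $0$ and $-l$ remain. This bidisc is preserved by the involution $k\mapsto l-\bar k$, and complex conjugation of Bloch solutions exchanges the two modes. Put $f^\sharp(k)=\overline{f(l-\bar k)}$. After its rows are divided by $4\zeta$ and $4\zeta^\sharp$, the reduced $2\times2$ matrix has the form
\begin{equation}\label{matrix}
\begin{pmatrix}s&b\\ b^\sharp&t\end{pmatrix},\qquad
t=s^\sharp,\quad (s,t,b)=(\eta,\ l/2-\zeta,\ 0)+O(|l|^{-1}).
\end{equation}
On a slightly smaller bidisc, $(s,t)$ are coordinates and the derivatives of $b$ are $O(|l|^{-1})$. The determinant $st-bb^\sharp$ has exactly one critical point there. By the Morse lemma, there are coordinates $(\hat s,\hat t)=(\eta,l/2-\zeta)+o(1)$ on the bidisc of radius $3\delta$ in which $F$ is given by
\begin{equation}\label{morse}
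\hat s\,\hat t=c_l,\qquad c_l\to0 \text{ as } l\to\infty .
\end{equation}
We call this piece of $F$ the handle $l$. It is \emph{open} if $c_l\neq0$ and \emph{closed} if $c_l=0$.

\begin{lemma}\label{lemgenus}
If $V$ is finite-gap at $\lambda$, then only finitely many handles are open.
\end{lemma}

\begin{proof}
Let $S'$ be the image of $S$ under $k\mapsto-\bar k$. Modulo $\Gamma^*$, an open handle is an embedded annulus with one end on $S$ and the other on $S'$. Let $w_l=\{|\hat s|=|\hat t|\}$ be its waist.

The function $\zeta-\bar\eta$ is invariant under $\Gamma^*$ and under $k\mapsto-\bar k$. It equals $l/2+o(1)$ on $w_l$. It is within $8\delta$ of $l'/2$ on the handle $l'$, and at distance at least $\delta/2$ from $\Gamma^*/2$ on $S\cup S'$. Hence $w_l$ meets neither $S\cup S'$ nor any other handle.

Fix an open handle $l_0$. For any other open handle $l$, form a loop that passes from $S$ to $S'$ through $l$ and returns through $l_0$. It crosses $w_l$ once and misses $w_{l'}$ for $l'\neq l,l_0$. If infinitely many handles are open, the intersection form of the normalization has infinite rank, and the genus is infinite.
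\end{proof}

\begin{lemma}\label{lemend}
Assume that only finitely many handles are open. Then $V$ is smooth. For large $R$, the functions $\eta(\zeta)$ and $\mu(\cdot,\zeta)\in C^\infty(\R^2/\Gamma)$ extend holomorphically to $D=\{|\zeta|>R\}\cup\{\infty\}$, with $\eta(\infty)=0$ and $\mu(\cdot,\infty)=1$.
\end{lemma}

\begin{proof}
Consider a closed handle with $l$ large. The critical point of $st-bb^\sharp$ is unique, so it is fixed by the involution. At this point $t=\bar s$ and $b^\sharp=\bar b$, so $c_l=0$ means $|s|=|b|$. Vanishing of the $t$-derivative gives
\[
s=b\,\partial_tb^\sharp+b^\sharp\partial_tb=O(|b|/|l|).
\]
Hence the whole matrix \eqref{matrix} vanishes at the critical point.

The branch $\hat s=0$ is a graph over $\zeta$, and $t$ is a coordinate on it. So the null vector $(1,-b^\sharp/t)$ is holomorphic on this branch. This extends $\eta$ and $\mu$ across the disc $|\zeta-l/2|\leq\delta$. By the maximum principle, $\eta\to0$ and $\mu\to1$ in $L^2$ as $\zeta\to\infty$. Thus the singularity at infinity is removable.

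Write
\begin{equation}\label{wave}
\psi_+(x,\zeta)=e^{i(\zeta\zb+\eta z)}\mu=e^{i\zeta\zb}m(x,\zeta),\qquad
m=\sum_{j\geq0}\xi_j(x)\zeta^{-j},\quad \xi_0=1 .
\end{equation}
The equation $4\partial(i\zeta+\db)m=Vm$ gives
\begin{equation}\label{trace}
V=4i\,\partial\xi_1 .
\end{equation}
If $V\in W^{r,p}$ for all $p<\infty$, then elliptic regularity and Cauchy's formula in $\zeta$ give $\xi_1\in W^{r+2,p}_{\rm loc}$. So $V\in W^{r+1,p}$ by \eqref{trace}. Hence $V$ is smooth, and the same argument shows that $\mu$ is holomorphic with values in $C^\infty$.
\end{proof}

\section{Meromorphic continuation in the space variable}\label{S3}

In this section we assume that only finitely many handles are open. We enlarge $R$ when needed. We may also multiply $\mu$ by a holomorphic function of $\zeta$ equal to $1$ at infinity, since this preserves \eqref{wave} and \eqref{trace}.

\begin{proposition}\label{propmero}
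There is an entire function $\tau\not\equiv0$ on $\C^2$ such that $\tau(x)m(x,\zeta)$ extends holomorphically to $\C^2\times D$. For each $\zeta$, both $\tau$ and $\tau m$ are bounded by $e^{C(1+|x|^2)}$. The potential $V$ extends to a meromorphic function on $\C^2$ which is holomorphic near $\R^2$.
\end{proposition}

We will find a linear integral equation in $\zeta$, independent of $x$, that the Bloch solutions satisfy. The rest of the Fermi curve, with its possible singularities, plays no role.

For real $x$, put $\psi_-(x,\zeta)=\overline{\psi_+(x,-\bar\zeta)}$. Then $\psi_a=e^{ik_a(\zeta)\cdot x}\mu_a$ for $a=\pm$. In the coordinates $(\zeta,\eta)$,
\[
k_+(\zeta)=(\zeta,\eta(\zeta)),\qquad k_-(\zeta)=(\eta^*(\zeta),\zeta),\qquad \eta^*(\zeta)=\overline{\eta(\bar\zeta)} .
\]
Let $\epsilon_\pm=\pm1$. For two solutions $f,g$ of $\Delta f=Vf$, the form
\[
\omega(f,g)=(g\db f-f\db g)\,d\zb-(g\partial f-f\partial g)\,dz
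\]
is closed.

\begin{lemma}\label{lemkernel}
After a normalization of $\mu$, for $a,b\in\{+,-\}$ the form $\omega(\psi_a(\cdot,\zeta),\psi_b(\cdot,-\zeta'))$ has a primitive
\[
\Omega_{ab}(x;\zeta,\zeta')=e^{i(k_a(\zeta)-k_b(\zeta'))\cdot x}\phi_{ab},\qquad
\phi_{ab}=\delta_{ab}\,\epsilon_a\frac{\zeta+\zeta'}{\zeta-\zeta'}+h_{ab}(x;\zeta,\zeta'),
\]
where $h_{ab}$ is holomorphic on $D\times D$ with values in $C^\infty(\R^2/\Gamma)$. Moreover, for finite $\zeta$,
\begin{equation}\label{atinf}
\phi_{ab}(x;\zeta,\infty)=-\epsilon_b\,\mu_a(x,\zeta).
\end{equation}
\end{lemma}

\begin{proof}
Let $(P,Q)=k_a(\zeta)-k_b(\zeta')$. The form equals $e^{i(P\zb+Qz)}(\alpha\,d\zb+\beta\,dz)$ with periodic $\alpha,\beta$. Since it is closed, we obtain a primitive by giving $\phi_{ab}$ the Fourier coefficients
\begin{equation}\label{coef}
\phi_n=\frac{\alpha_n}{i(P+n/2)}=\frac{\beta_n}{i(Q+\bar n/2)} .
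\end{equation}
Let $\zeta'\to\infty$. For $b=+$ we have $\alpha/\zeta'\to i\mu_a$ and $P/\zeta'\to-1$. For $b=-$ we have $\beta/\zeta'\to-i\mu_a$ and $Q/\zeta'\to-1$. This gives \eqref{atinf}. Since $\overline{\omega(f,g)}=-\omega(\bar f,\bar g)$, it suffices to prove the remaining claims for $a=+$.

Let $b=+$. Then $\beta$ and $Q$ are holomorphic on $D\times D$, and $Q$ is small. By the second formula in \eqref{coef}, the modes $n\neq0$ sum to a holomorphic function. Put $u=1/\zeta$, $u'=1/\zeta'$ and $\mu'=\mu(\cdot,-\zeta')$. The first formula gives
\[
\phi_0=\frac{(u+u')[\mu\mu']-2iuu'[\mu'\db\mu]}{u'-u}.
\]
On the diagonal the numerator is $2u\,r(\zeta)$, where $r=[\mu\mu']-iu[\mu'\db\mu]$. Integration by parts shows that $r$ is even, and $r(\infty)=1$. Dividing $\mu$ by $\sqrt r$, we arrange that $r\equiv1$. Then $\phi_0-(u+u')/(u'-u)$ is holomorphic, as required.

Let $b=-$, so that $P=\zeta-\eta^*(\zeta')$ and $Q=\eta(\zeta)-\zeta'$. The functions $\alpha_n/\zeta$, $(P+n/2)/\zeta$, $\beta_n/\zeta'$ and $(Q+\bar n/2)/\zeta'$ are holomorphic on $D\times D$. Hence $\phi_n$ is holomorphic except possibly at finite points where $P+n/2=Q+\bar n/2=0$. These points are isolated, because the derivatives of $\eta$ and $\eta^*$ are small. They are removable by Hartogs' theorem. On any torus $|\zeta|=|\zeta'|=R'>R$, formula \eqref{coef} shows that $\phi_n$ decays rapidly in $n$. By the maximum principle, the Fourier series converges in $C^\infty$, locally uniformly on $D\times D$.
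\end{proof}

Below, $\oint$ denotes the average over the circle $|\zeta'|=2R$.

\begin{lemma}\label{lemidentity}
For $x,x'\in\R^2$, $|\zeta|>2R$ and $a=\pm$,
\[
G_a(x,x';\zeta):=\sum_{b=\pm}\epsilon_b\oint\Omega_{ab}(x;\zeta,\zeta')\,\psi_b(x',\zeta')=0 .
\]
\end{lemma}

\begin{proof}
First let $x=x'$. The exponentials depending on $\zeta'$ cancel, so we can move the contour to infinity. By \eqref{atinf}, the average over a large circle is $-2\psi_a(x,\zeta)$. After multiplication by $d\zeta'/\zeta'$, the integrand has residue $-2\psi_a(x,\zeta)$ at $\zeta'=\zeta$. The two contributions cancel, so
\begin{equation}\label{diag}
G_a(x',x';\zeta)=0 .
\end{equation}

Now fix $x'$ and put
\[
K(x)=\sum_b\epsilon_b\oint\psi_b(x,-\zeta')\psi_b(x',\zeta').
\]
Then $\Delta K=VK$ and $d_xG_a=\omega(\psi_a(\cdot,\zeta),K)$. The function $g=e^{-i\zeta\zb}G_+$ is holomorphic at $\zeta=\infty$, say $g=\sum_{j\geq0}g_j\zeta^{-j}$. The $d\zb$-component of $d_xG_+$ gives
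\[
(i\zeta+\db)g=K\,(i\zeta+\db)m-m\,\db K .
\]
Compare powers of $\zeta$. We get $g_0=K$ and, by induction, for $j\geq1$,
\[
g_j=2i^j\,\db^jK+\text{a combination of }K,\db K,\dots,\db^{j-1}K
\]
with smooth coefficients. By \eqref{diag}, every $g_j$ vanishes at $x'$. Hence $\db^jK(x')=0$ for all $j$. In the same way, $G_-$ gives $\partial^jK(x')=0$ for all $j$. Since $4\partial\db K=VK$, the function $K$ vanishes to infinite order at $x'$. Strong unique continuation yields $K\equiv0$. So $G_a$ does not depend on $x$, and \eqref{diag} finishes the proof.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{propmero}]
Let $\mathcal H=L^2(\{|\zeta|=2R\};\C^2)$. Let $\Pi$ be the orthogonal projection onto the subspace $\mathcal H_-$ spanned by the strictly negative powers of $\zeta$. Apply Lemma \ref{lemidentity} with its first argument equal to $0$, and keep the negative powers of $\zeta$. Since $(\zeta+\zeta')/(\zeta-\zeta')=1+2\sum_{j\geq1}(\zeta'/\zeta)^j$, the vector $\Psi_x=(\psi_+(x,\cdot),\psi_-(x,\cdot))$ satisfies
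\begin{equation}\label{inteq}
\Pi\Psi_x+\mathcal K\Psi_x=0,\qquad
(\mathcal Kf)_a=\tfrac12\,\Pi\sum_b\epsilon_b\oint h_{ab}(0;\zeta,\zeta')f_b(\zeta'),
\end{equation}
for all $x\in\R^2$. The kernels $h_{ab}$ are holomorphic on $D\times D$. Hence $\mathcal K$ vanishes on $\mathcal H_-$, and its singular values decay geometrically.

Write $\Psi_x=E_x(\mathbf 1+f_x)$, where $E_x=\operatorname{diag}(e^{i\zeta\zb},e^{i\zeta z})$, $\mathbf 1=(1,1)$ and $f_x\in\mathcal H_-$. As $E_x^{-1}$ is entire in $\zeta$, we have $\Pi E_x^{-1}\Pi=\Pi E_x^{-1}$. Applying $\Pi E_x^{-1}$ to \eqref{inteq}, we obtain
\begin{equation}\label{fred}
(I+A_x)f_x=-A_x\mathbf 1,\qquad A_x=\Pi E_x^{-1}\mathcal KE_x .
\end{equation}

The trace class operator $A_x$ is entire in $x\in\C^2$, and its singular values satisfy $\sigma_j\leq e^{C(1+|x|)-cj}$. Let $\tau(x)=\det(I+A_x|_{\mathcal H_-})$. Then $\tau(0)=1$. Both $\tau$ and $\tau\,(I+A_x|_{\mathcal H_-})^{-1}$ are entire and bounded by $\prod_j(1+\sigma_j)\leq e^{C'(1+|x|^2)}$. By \eqref{fred}, this proves the claims about $m$, with $R$ replaced by $2R$.

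By \eqref{trace}, $\tau^2V$ agrees on $\R^2$ with an entire function $T$. Since $V$ is smooth, at each real point $\tau^2$ divides $T$ in the ring of formal power series. It therefore divides $T$ in the ring of convergent power series, over which the formal ring is faithfully flat. Thus $T/\tau^2$ is holomorphic near $\R^2$.
\end{proof}

\section{Poles of the potential}\label{S4}

In this section we assume that only finitely many handles are open at each of two real energies $\lambda_1\neq\lambda_2$. Proposition \ref{propmero} then applies to both $V-\lambda_1$ and $V-\lambda_2$. The polar divisor of $V$ in $\C^2$ is disjoint from $\R^2$. It is invariant under $\Gamma$ and under complex conjugation.

\begin{lemma}\label{lemline}
Every irreducible component $Z$ of the polar divisor is a line $\nu\cdot x=c$, where $\nu$ is a real unit vector and $\im c\neq0$. Let $(u,v)$ be Cartesian coordinates with $v=\nu\cdot x-c$. Near a generic point of $Z$,
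\begin{equation}\label{laurent}
V=\frac{N(N+1)}{v^2}+V_0(u)+O(v^2)
\end{equation}
for some integer $N\geq1$.
\end{lemma}

\begin{proof}
The lines $z=\text{const}$ and $\zb=\text{const}$ meet $\R^2$, so $Z$ is not one of them. Near a generic point, $Z$ is therefore given by $z=f(u)$, $\zb=g(u)$ with $f'g'\neq0$. Introduce local coordinates $(u,v)$ by
\[
z=f(u+iv),\qquad \zb=g(u-iv).
\]
Then $Z=\{v=0\}$. For $\lambda\in\{\lambda_1,\lambda_2\}$, the Schr\"odinger equation becomes
\begin{equation}\label{conf}
\psi_{uu}+\psi_{vv}=U\psi,\qquad U=\rho\,(V-\lambda),\qquad \rho=f'(u+iv)\,g'(u-iv).
\end{equation}

Take $\psi=e^{i\zeta\zb}m$ from Proposition \ref{propmero}. Let $N$ be the least integer such that $v^Nm$ is holomorphic in $(u,v,\zeta)$. We have $N\geq0$, because $m(x,\infty)=1$. Then
\[
\psi=v^{-N}\sum_{j\geq0}a_j(u,\zeta)v^j,\qquad a_0=e^{i\zeta g(u)}b(u,\zeta),
\]
where $b\not\equiv0$ is holomorphic at $\zeta=\infty$. Equation \eqref{conf} shows that $U=N(N+1)v^{-2}+\sum_{r\geq-1}U_r(u)v^r$ and
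\begin{equation}\label{rec}
j(2N+1-j)\,a_j=\partial_u^2a_{j-2}-\sum_{r\geq-1}U_r\,a_{j-2-r},
\end{equation}
with $a_j=0$ for $j<0$. For $1\leq j\leq2N$ the factor on the left is positive, and \eqref{rec} expresses $a_j$ through $a_0$. For $j=2N+1$ we obtain $La_0=0$, where $L$ is a differential operator in $u$ that does not depend on $\zeta$.

We claim that $L=0$. Otherwise let $\ell(u)\partial_u^p$ be its leading term, and let $b_0(u)\zeta^{-q}$ be the leading term of $b$. Then $e^{-i\zeta g}La_0$ has the non-zero leading term $\ell\,(ig')^pb_0\,\zeta^{p-q}$, a contradiction.

By \eqref{rec}, $L$ is a sum, with positive weights, over the ways of going from $0$ to $2N+1$ in positive integer steps. A step of length $2$ contributes the factor $\partial_u^2-U_0$. A step of length $r+2\neq2$ contributes $-U_r$. At least one step is odd. So the coefficient of $\partial_u^{2N}$ is a negative multiple of $U_{-1}$, and $U_{-1}=0$. Since $V$ has a pole on $Z$, it follows that $N\geq1$. Now the coefficient of $\partial_u^{2N-2}$ is a negative multiple of $U_1$. We have shown that
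\begin{equation}\label{odd}
U_{-1}=U_1=0\qquad\text{for }\lambda=\lambda_1\text{ and for }\lambda=\lambda_2 .
\end{equation}

The two functions $U$ differ by $(\lambda_2-\lambda_1)\rho$. By \eqref{odd},
\[
0=\partial_v\rho|_{v=0}=i(f''g'-f'g'').
\]
Thus $f'/g'$ is constant, and $Z$ is a line $\nu\cdot x=c$. If $\nu$ were not proportional to a real vector, $x\mapsto\nu\cdot x$ would map $\R^2$ onto $\C$, and $Z$ would meet $\R^2$. So we may take $\nu$ real, and then $\im c\neq0$. Finally, choose $f$ and $g$ affine with $\rho=1$. Then \eqref{odd} gives \eqref{laurent}.
\end{proof}

\begin{lemma}\label{lemperp}
Any two polar lines of $V$ are parallel or perpendicular.
\end{lemma}

\begin{proof}
Let $Z_1,\dots,Z_r$, $r\geq 2$, be all polar lines through a point $p\in\C^2$. Let $\nu_j=(-\sin\theta_j,\cos\theta_j)$ be their normals. By \eqref{laurent}, there are constants $g_j>0$ such that
\[
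V-\sum_{j=1}^r\frac{g_j}{(\nu_j\cdot(x-p))^2}
\]
is holomorphic near $p$. Again by \eqref{laurent}, the normal derivative of $V-g_1(\nu_1\cdot(x-p))^{-2}$ vanishes on $Z_1$. Its pole of order three at $p$ gives
\begin{equation}\label{locus}
\sum_{j=2}^rg_j\,\frac{\cos(\theta_j-\theta_1)}{\sin^3(\theta_j-\theta_1)}=0 .
\end{equation}
This holds for any numbering of the lines.

The map $x\mapsto\im x$ sends each polar line to a real line with the same normal that misses the origin. The lines $\im Z_j$ divide $\R^2$ into $2r$ sectors with vertex $y=\im p$. Suppose that one sector has angle at least $\pi/2$. We can then number the lines so that $\theta_1<\dots<\theta_r\leq\theta_1+\pi/2$. All terms in \eqref{locus} are non-negative, so $r=2$ and the two lines are perpendicular.

Call $p$ oblique if two polar lines cross there at an angle other than $\pi/2$. We have shown that all sectors at an oblique point are acute.

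Assume that oblique points exist. They form a closed, discrete, $\Gamma$-invariant set, so we can choose one with $|y|$ minimal. The origin lies inside one of the sectors, bounded by $\im Z_1$ and $\im Z_2$, say. Hence $-y=e_1+e_2$, where $e_j$ is parallel to $\im Z_j$ and $e_1\cdot e_2>0$.

The conjugate line $\overline{Z_2}$ is also polar, and it crosses $Z_1$ at an oblique point $p'$. The point $\im p'$ lies on $y+\R e_1$ and on $-y+\R e_2$, so $\im p'=e_1-e_2$. But
\[
|e_1-e_2|<|e_1+e_2|=|y|,
\]
which contradicts the choice of $p$.
\end{proof}

\begin{proposition}\label{propsep}
Under the assumption of this section, $V$ is separable finite-gap.
\end{proposition}

\begin{proof}
By Lemma \ref{lemperp}, we can rotate the coordinates so that every polar line is $x_1=\text{const}$ or $x_2=\text{const}$. By \eqref{laurent}, $W=\partial_{x_1}\partial_{x_2}V$ has no polar divisor, so it is entire.

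Fix a large $\zeta$ and let $\psi=\psi_+(\cdot,\zeta)$ at the energy $\lambda_1$. By Proposition \ref{propmero}, $\psi$ and its derivatives are meromorphic functions of finite order. We use the lemma of the logarithmic derivative \cite{vit}: if $f\not\equiv0$ is meromorphic of finite order on $\C^n$, then the mean of $\log^+|\partial_{x_j}f/f|$ over the sphere of radius $r$ is $O(\log r)$, for $r$ outside a set of finite measure. The same bound follows for each quotient $\partial_x^\alpha\psi/\psi$.

Since $V=\lambda_1+\Delta\psi/\psi$, the function $W$ is a polynomial in these quotients, and it obeys the same bound. As $\log^+|W|$ is subharmonic, $W$ is a polynomial in $x$. It is periodic with average zero, so $W=0$. Thus $V=V_1(x_1)+V_2(x_2)$. The Fourier series of $V$ shows that each $V_j$ is periodic on $\R$ and $\Gamma$-periodic on $\R^2$.

The operator $-\partial_{x_1}^2+V_1$ commutes with $-\Delta+V$ and with translations by $\Gamma$. On $S$ the space of Bloch solutions is one dimensional. Hence
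\[
(-\partial_{x_1}^2+V_1)\psi_+=E(\zeta)\psi_+ .
\]
By \eqref{wave} and analytic continuation, this holds for all large $\zeta$, with $E$ holomorphic and $E(\zeta)=\zeta^2+O(1)$. The function $k_1=\zeta+\eta(\zeta)$ is a coordinate near infinity. For all large real $k_1$, the solution $x_1\mapsto\psi_+((x_1,0),\zeta)$ is bounded and non-zero, so $E$ belongs to the spectrum of $V_1$. This spectrum therefore contains a half-line. The same argument, with $k_2=-i(\zeta-\eta)$, applies to $V_2$.
\end{proof}

\section{Proof of Theorems \ref{thm1}, \ref{thm2} and \ref{thm3}}\label{S5}

We use the following classical facts about a one dimensional finite-gap potential $V_j$. Its Bloch spectrum is parametrized by an affine hyperelliptic curve $C_j$, on which the energy $E_j$ and the differential $dk_j$ are algebraic. If $[V_j]=0$, then near infinity there is a convergent expansion in even powers,
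\begin{equation}\label{oned}
E_j(k_j)=k_j^2+c_jk_j^{-2}+d_jk_j^{-4}+\cdots,\qquad c_j=\tfrac14[V_j^2].
\end{equation}

Let $V=\sum_jV_j(x_j)$ be separable finite-gap. The operators $-\partial_{x_j}^2+V_j$ commute, so they have a joint eigenfunction in each non-zero space of Bloch solutions. Choose a mode $n\in\Gamma^*$ present in this eigenfunction, and restrict its Fourier series to the coordinate lines through $n$. This shows that $B(V)/\Gamma^*$ is the image of $C_1\times\dots\times C_d$ under
\begin{equation}\label{product}
(p_1,\dots,p_d)\mapsto\Big(k_1(p_1),\dots,k_d(p_d),\ \sum_jE_j(p_j)\Big).
\end{equation}

\begin{proof}[\bf Proof of Theorem \ref{thm1}]
Clearly (2) implies (1). By Lemma \ref{lemgenus} and Proposition \ref{propsep}, (1) implies (3).

Assume (3). By \eqref{product}, $F_\lambda(V)/\Gamma^*$ is the image of the affine algebraic curve $\{E_1+E_2=\lambda\}\subset C_1\times C_2$. At the ends of this curve $k_1\to\infty$ and $k_1^2+k_2^2=O(1)$, so $|\im k|\to\infty$. The map is thus proper and finite. Hence the normalization of its image has finite genus, which is (2).
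\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm2}]
By Theorem \ref{thm1}, applied first to $Y$ and then to $X$, the potential $X$ is separable finite-gap in some Cartesian coordinates. At each of the two energies $\lambda_1,\lambda_2$, the potentials $X$ and $Y$ have the same function $\eta(\zeta)$. By \eqref{sheet}, $[X]=[Y]$. So we may assume that all four components have average zero.

For $V=V_1(x_1)+V_2(x_2)$, the function $\eta$ at the energy $\lambda$ solves
\begin{equation}\label{sum}
E_1(k_1)+E_2(k_2)=\lambda,\qquad k_1=\zeta+\eta,\quad k_2=-i(\zeta-\eta).
\end{equation}
By \eqref{oned},
\[
4\zeta\eta=\lambda+\frac{c_2-c_1}{\zeta^2}+\frac{\lambda[V^2]/8-d_1-d_2}{\zeta^4}+O(\zeta^{-6}).
\]
If the axes of $V$ are rotated by an angle $\theta$, the coefficient of $\zeta^{-4}$ is multiplied by $e^{4i\theta}$. So the two Fermi curves determine $e^{4i\theta}[V^2]$. Hence either $X=Y=0$, or the axes of $X$ and $Y$ agree modulo $\pi/2$. In both cases $X=X_1(x_1)+X_2(x_2)$.

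Write $E_j^X(k)-E_j^Y(k)=f_j(k^2)$, where $f_j$ is holomorphic near infinity and vanishes there. Put $w=k_1^2$. By \eqref{sum},
\[
f_2\big(\lambda_1-w+O(w^{-1})\big)=-f_1(w)=f_2\big(\lambda_2-w+O(w^{-1})\big).
\]
If $f_2$ had a zero of finite order $n\geq1$ at infinity, the two outer terms would differ by a non-zero multiple of $w^{-n-1}(1+o(1))$. Hence $f_2=0$ and $f_1=0$. So $X_j$ and $Y_j$ have the same Hill discriminant with respect to a common period, and they are Floquet isospectral.
\end{proof}

For Theorem \ref{thm3} we need two more lemmas.

\begin{lemma}\label{lemalg2}
Let $d=2$ and let $V$ have an algebraic dispersion relation. For all but finitely many real $\lambda$, only finitely many handles of $F_\lambda(V)$ are open.
\end{lemma}

\begin{proof}
For all but finitely many $\lambda$, the jets in $J(V)$ with first entry $\lambda$ lie in an algebraic set of dimension at most one. Fix such a real $\lambda$.

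On the sheet $S$ the eigenvalue $\lambda$ is algebraically simple, because the kernel is one dimensional and $[\mu(\cdot,\zeta)\mu(\cdot,-\zeta)]\neq0$. Also $\partial\lambda/\partial\eta\neq0$, because the root of \eqref{sheet} is simple. So along $S$ the derivatives $\eta'$ and $\eta''$ with respect to $\zeta$ are rational functions of the jet. They therefore satisfy a relation
\begin{equation}\label{ode}
\sum_{j=0}^NP_j(\eta')\,(\eta'')^j=0
\end{equation}
with polynomials $P_j$ and $P_N\neq0$. By analytic continuation, \eqref{ode} holds on every open handle with $l$ large.

Suppose that infinitely many handles are open, and fix $w\neq0$. At the point $(\hat s,\hat t)=\sqrt{c_l}\,(w^{-1},w)$ of \eqref{morse}, we have $\eta'\to w^{-2}$ and $\sqrt{c_l}\,\eta''\to2w^{-3}$ as $l\to\infty$. In particular $\eta''\to\infty$. So \eqref{ode} gives $P_N(w^{-2})=0$ for every $w\neq0$, a contradiction.
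\end{proof}

\begin{lemma}\label{lemaverage}
Let $d\geq3$ and $\gamma\in\Gamma\setminus\{0\}$. Regard $\tilde V(x)=\int_0^1V(x+t\gamma)\,dt$ as a potential on $\gamma^\perp$, with dual lattice $\Gamma^*\cap\gamma^\perp$. If $V$ has an algebraic dispersion relation, then so does $\tilde V$.
\end{lemma}

\begin{proof}
Take the last coordinate axis along $\gamma$ and write $k=(k',\kappa)$. Let $\tilde\lambda(k')$ be an algebraically simple eigenvalue of $H_{\tilde V}(k')$, for $k'$ near $k_0'$. Let $T$ be large, $|\kappa-iT|\leq T/2$, and let $E$ stay bounded. For $n\in\Gamma^*$ with $n_d\neq0$ we have $|n_d|\geq2\pi/|\gamma|$, and hence
\[
|(k+n)^2-\kappa^2-E|=\big||n|^2+2\kappa n_d+O(1+|n|)\big|\geq cT .
\]
Eliminating these modes reduces $H_V(k)-\kappa^2-E$ to $H_{\tilde V}(k')-E$ plus a holomorphic family of operators of norm $O(T^{-1})$. So $H_V(k)$ has an algebraically simple eigenvalue
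\[
\lambda(k)=\kappa^2+\tilde\lambda(k')+O(T^{-1}).
\]
Cauchy's estimates at $(k_0',iT)$ give $\lambda_\kappa=2\kappa+O(T^{-2})$. They also give, as $T\to\infty$,
\begin{equation}\label{limit}
\Big(\lambda-\frac{\lambda_\kappa^2}{4},\ \nabla_{k'}\lambda,\ \nabla_{k'}^2\lambda,\ \frac1{\lambda_\kappa}\Big)\longrightarrow
\big(\tilde\lambda,\nabla\tilde\lambda,\nabla^2\tilde\lambda,0\big)(k_0').
\end{equation}

The left side of \eqref{limit} is a rational function of the jet of $\lambda$. Let $A$ be the Zariski closure of its values on $J(V)\cap\{\lambda_\kappa\neq0\}$. Then $\dim A\leq d$, and the last coordinate does not vanish identically on any component of $A$. So its zero set in $A$ has dimension at most $d-1$. By \eqref{limit}, this zero set contains $J(\tilde V)\times\{0\}$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm3}]
If $V$ is separable finite-gap, then \eqref{product} shows that its dispersion relation is algebraic, since $dE_j/dk_j$ and $d^2E_j/dk_j^2$ are rational functions on $C_j$.

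We prove the converse by induction on $d$. The case $d=2$ follows from Lemma \ref{lemalg2} and Proposition \ref{propsep}. Let $d\geq3$, and let $n,n'$ be non-zero vectors in the Fourier support of $V$, possibly equal. Choose $\gamma\in\Gamma\setminus\{0\}$ orthogonal to both. The average $\tilde V$ has the same Fourier coefficients as $V$ on $\gamma^\perp$. By Lemma \ref{lemaverage} and the induction hypothesis, it is separable finite-gap. Hence $n$ and $n'$ are parallel or perpendicular, and the part of the Fourier series of $V$ on the line $\R n$ is a one dimensional finite-gap potential. Thus the Fourier support of $V$ lies on mutually perpendicular lines, and $V$ is separable finite-gap.
\end{proof}

\end{document}
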